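# The Held–Karp Relaxation: High-Accuracy Algorithms and Equivalence with Linear Programming

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider the Held–Karp relaxation of the traveling salesman problem: find cheapest nonnegative edge weights that put weight at least 2 on every cut. It has a near-linear-time approximation scheme whose running time is polynomial in $1/\varepsilon$. With polylogarithmic dependence on $1/\varepsilon$, the best bound we know of is cubic in the number of edges. We apply the 2-respecting cut technique of Mukhopadhyay and Nanongkai [STOC'20] to this regime and obtain the following randomized results, up to polylogarithmic factors in the costs and in $1/\varepsilon$.

* An $n^{2.5+o(1)}$-time algorithm for the symmetric and asymmetric relaxations on $n$ cities. The cutting-plane method takes $n^6$ time.
* An $m^{2.38}$-time algorithm when the metric is given by a graph with $m$ edges. The cutting-plane method takes $m^3$ time.
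* An equivalence: measured in $m$, the relaxation has the same exponent as general linear programming with $m$ nonzeros. This holds already for cubic graphs.

The main step shows that, around any point satisfying the cut constraints, those constraints can be replaced by a sparse system of $n^{1+o(1)}$ equations in nonnegative variables.

## 1 Introduction

**Held–Karp relaxation.** Let $G=(V,E)$ be a connected graph with $n$ vertices, $m$ edges and positive costs $c$. For $\emptyset\ne S\subsetneq V$, write $x(S)$ for the total $x$-weight of the edges with exactly one endpoint in $S$. The relaxation is

$$\min\{c^\top x:\ x\ge0,\ \ x(S)\ge2\text{ for all }S\}.\tag{HK}$$

The *subtour LP* [DFJ54, HK70] is the same program on a complete graph, with every degree required to equal 2. On the shortest-path metric of $G$, its value equals that of (HK) [GB93]. The *asymmetric subtour LP* has a variable for each arc, in- and out-degrees equal to 1, and weight at least 1 leaving each set.

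A line of approximation schemes starting with [PST95] led to the $\tilde O(m/\varepsilon^2)$-time algorithm of Chekuri and Quanrud for (HK) [CQ17b]. We study *high-accuracy* algorithms, whose time is polylogarithmic in $1/\varepsilon$. There are two standard ones. The flow formulation has $\Theta(mn)$ variables and can be given to an LP solver. The cutting-plane method [JLSW20], with Karger's min-cut algorithm [Kar00] as its oracle, takes $\tilde O(m^3)$ time. We are not aware of a subcubic bound even for $m=O(n)$.

An explicit LP with $m$ variables, by contrast, is solvable in $\tilde O(m^{2.38})$ time [CLS21]. This raises two questions. Do the exponentially many constraints make (HK) harder than an explicit LP of the same size? Or does its graph structure make it easier, as happens for maximum flow? We show that the answer to both is no.

**Near-minimum cuts.** Close to a feasible point, only its near-minimum cuts matter. This alone is not enough, because there can be $\Theta(n^2)$ of them. Mukhopadhyay and Nanongkai [MN20] showed how to *search* the $\Theta(n^2)$ cuts that cross a spanning tree twice using only $\tilde O(n)$ probes. We use the same structure to *describe* such cuts by few linear constraints on unknown weights.

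**Our results.** Input numbers are integers of absolute value at most $U$. The notation $\tilde O$ hides factors polylogarithmic in the input size, $U$ and $1/\varepsilon$. As in the LP solvers we cite, time counts arithmetic operations.

**Theorem 1.1.** *With high probability (w.h.p.):*

1. *A feasible solution of the symmetric or asymmetric subtour LP of cost at most $\mathrm{OPT}+\varepsilon$ can be found in $\tilde O(n^{2.5+o(1)})$ time. The costs need not be metric.*
2. *A feasible solution of (HK) of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be found in $\tilde O(\min\{m^{2.38},\,n^{2.5+o(1)}\})$ time.*

| Reference | Time | Remark |
|---|---|---|
| [CQ17b] | $\tilde O(m/\varepsilon^2)$ | (HK), low accuracy |
| [JLSW20] with [Kar00] | $\tilde O(m^3)$, so $\tilde O(n^6)$ on $n$ cities | High accuracy |
| Here | $\tilde O(n^{2.5+o(1)})$ | High accuracy, also asymmetric |
| Here | $\tilde O(m^{2.38})$ | (HK), high accuracy |

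Theorem 1.1 follows from a reduction that allows arbitrary side constraints. Call an LP $\min\{c^\top v: Mv=b,\ v\ge0\}$ *$U$-bounded* if its entries are integers of absolute value at most $U$ and its feasible region is nonempty and satisfies $\|v\|_1\le U$. An *$\varepsilon$-solution* is a vector $v\ge0$ with $\|Mv-b\|_1\le\varepsilon$ and $c^\top v\le\mathrm{OPT}+\varepsilon$.

A *connectivity program* is a $U$-bounded LP in variables $v=(x,y)$, with $x$ indexed by $E$, to which the constraints $x(S)\ge k$ for all $S$ are added. Here $k\le U$ is a positive integer, and we assume that the program remains feasible. Its $\varepsilon$-solutions must also satisfy $x(S)\ge k-\varepsilon$ for all $S$.

**Theorem 1.2.** *Consider a connectivity program whose explicit part has $r$ rows and $N$ nonzeros. An $\varepsilon$-solution can be found w.h.p. by computing $(\varepsilon/14)$-solutions of $\tilde O(n^{o(1)})$ explicit LPs. Each is $\mathrm{poly}(nU)$-bounded and has $r+n^{1+o(1)}$ rows and $(N+m)n^{o(1)}$ nonzeros. The remaining work is $\tilde O((N+m)n^{o(1)})$.*

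There is also a converse.

**Theorem 1.3.** *An $\varepsilon$-solution of a $U$-bounded LP with $N$ nonzeros can be found by computing feasible $(1+\varepsilon')$-approximate solutions of $\tilde O(1)$ instances of (HK). The instances are cubic graphs with $\tilde O(N)$ edges. Their costs and $1/\varepsilon'$ are at most $\mathrm{poly}(NU/\varepsilon)$. The remaining work is $\tilde O(N)$.*

**Corollary 1.4.** *For every $a\ge1$, (HK) has a randomized $\tilde O(m^{a+o(1)})$-time high-accuracy algorithm if and only if bounded linear programming has a randomized $\tilde O(N^{a+o(1)})$-time one.*

We do not claim these bounds for computing an exact optimal vertex, whose coordinates can need $\Omega(n)$ bits [Pri10].

*Related work and comparisons.* Interesting edges, their detection by sampling, and the Monge structure of two paths all come from [MN20]. Tree packing is due to Karger [Kar00]. Chekuri and Quanrud [CQ17b] reuse a packing while the weights change, and Koh, Weinstein and Yingchareonthawornchai [KWY25] use 2-respecting cuts to approximate (HK) in parallel. Both algorithms depend polynomially on $1/\varepsilon$. Lee [Lee26] certifies the minimum cut of one fixed weighted graph with $\tilde O(n)$ cut queries, whereas we need one linear system that is valid for all feasible weights.

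Our outer loop is a form of in-out separation [BN07]. Hardness results in the style of Theorem 1.3 are known for two-commodity flow [Ita78, DKZ22] and for several other relaxations [PW19]. We borrow from them the idea of first reducing to three-variable constraints.

### 1.1 Technical overview

Keep a point $x$ that satisfies all cut constraints. Solve the relaxation that retains only the nearly tight cuts of $x$, and call its optimum $z$. A short step from $x$ towards $z$ violates no cut: the nearly tight cuts are satisfied by $z$, and the others have slack. Repeating this step converges geometrically. The task is therefore to write the relaxation compactly. By tree packing, it suffices to handle cuts that cross a given spanning tree $T$ at most twice.

**When $T$ is a path.** Take one tree edge from each half of the path. The cut values form a Monge matrix, up to sign and order conventions. We show that all its entries are at least $k$ exactly when each edge weight can be divided between the two halves so that one inequality per row and one per column holds. This replaces quadratically many constraints by linearly many.

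**When $T$ is a star.** Two leaves form a near-minimum cut only if each sends a constant fraction of its weight to the other. Each leaf thus has $O(1)$ possible partners.

**Handling a general tree.** As in [MN20], we decompose $T$ into paths and combine the two cases. A new difficulty is that dividing each edge weight costs an equation per edge, and we can afford only about $n$ equations. Instead we create a variable for each way of assigning the edge to a side in all of its subproblems at once. This is exponential in the number of subproblems where the choice matters. We make that number $O(\log^{3/4}n)$, using a shallower path decomposition and far fewer than $\log n$ trees.

### 1.2 Organization

Section 2 states the tools. Section 3 treats one tree, and Section 4 combines several trees. Section 5 proves Theorems 1.1 and 1.2. Section 6 proves Theorem 1.3.

## 2 Preliminaries

**Notation.** We allow parallel edges. We assume $m=O(n^2)$, $\varepsilon\le1$ and $\log(U/\varepsilon)\le\mathrm{poly}(n)$, and that LPs have no zero rows or columns. Put

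$$\beta=\max\{36,\ 2^{\lceil\log_2^{3/4}n\rceil}\},\qquad L=\lfloor\log_\beta n\rfloor+1 .$$

Then $L=O(\log^{1/4}n)$, and both $\log n$ and $2^{O(L^3)}$ are at most $\beta^{O(1)}=n^{o(1)}$.

Fix a rooted spanning tree $T$. For a tree edge $e$, let $e^\downarrow$ be the set of vertices below it. For $g\in E$, let $\pi_g$ be the tree path between its endpoints. For weights $z$ and distinct tree edges $e,f$, define

$$d_z(e)=\sum_{g:\,e\in\pi_g}z_g,\qquad w_z(e,f)=\sum_{g:\,e,f\in\pi_g}z_g .$$

The cut whose only tree edge is $e$ has weight $d_z(e)$. The cut whose tree edges are exactly $e$ and $f$ has weight

$$\mathsf{cut}_z(e,f)=d_z(e)+d_z(f)-2w_z(e,f).\tag{1}$$

In Sections 3 and 4, $x$ is a known weight vector whose cuts all have weight at least $\lambda>0$, and $z$ is the unknown. A cut $S$ is *critical* if $x(S)\le(1+1/\beta)\lambda$. There are $n^{O(1)}$ critical cuts [Kar00].

**Theorem 2.1 (Tree packing [NW61, CQ17a]).** *There is a distribution on spanning trees, which can be sampled in $\tilde O(m\beta^2)$ time, such that for every edge $g$,*

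$$\Pr[g\in T]\le\frac{2x_g}{(1-1/\beta)\lambda}.$$

This is a normalized $(1-1/\beta)$-approximate fractional tree packing. The optimal packing has value at least $\lambda/2$.

**Theorem 2.2 (LP solvers).** *An $\varepsilon$-solution of a $U$-bounded LP with $r$ rows and $N$ nonzeros can be computed w.h.p. in time $\tilde O((N+r^2)\sqrt r)$ [LS15], and also in time $\tilde O(N^{2.38})$ [CLS21].*

These solvers assume full row rank, and [LS15] assumes an interior starting point. Both are obtained in the usual way. Replace the equations by $Mv+p-q=b$, confine all variables to $[0,\mathrm{poly}(NU)]$, and charge $\mathrm{poly}(NU)/\varepsilon$ per unit of $p$ and $q$.

**Range sampling.** Number the vertices in depth-first order and view edges as points in the plane, as in [MN20]. The edges leaving $e^\downarrow$ occupy two rectangles. After $\tilde O(m)$ preprocessing, a range tree with weight sums samples such an edge $g$ with probability $x_g/d_x(e)$ in $\tilde O(1)$ time.

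## 3 A compact formulation for 2-respecting cuts

### 3.1 When the tree edges lie on a path

A *block* is a pair of nonempty lists $P=(e_1,\dots,e_p)$ and $Q=(f_1,\dots,f_q)$ such that the distinct edges $e_p,\dots,e_1,f_1,\dots,f_q$ occur in this order along a path of $T$. They need not be consecutive. The *length* of the block is $p+q$.

An edge $g\in E$ *spans* the block if $\pi_g$ meets both lists. In that case $\pi_g$ meets them in prefixes $e_1,\dots,e_{i(g)}$ and $f_1,\dots,f_{j(g)}$. The edge is *undecided* if $i(g)<p$ and $j(g)<q$.

A *split* of $z\ge0$ writes $z_g=z_g^P+z_g^Q$ with nonnegative parts for every spanning edge, subject to two rules:

* If $j(g)=q$, then $z_g^Q=0$.
* If $j(g)<q$ and $i(g)=p$, then $z_g^P=0$.

Thus only undecided edges offer a choice. Given a split, define the following sums over spanning edges:

$$h_i=\sum_{g:\,i(g)\ge i}z_g^P,\qquad h'_j=\sum_{g:\,j(g)\ge j}z_g^Q .$$

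**Lemma 3.1.** *We have $\mathsf{cut}_z(e_i,f_j)\ge k$ for all $i,j$ if and only if there are a split and a real number $\theta$ such that*

$$d_z(e_i)-2h_i\ge\theta\ \text{ for all }i,\qquad d_z(f_j)-2h'_j\ge k-\theta\ \text{ for all }j.\tag{2}$$

*Proof.* An edge counted in $w_z(e_i,f_j)$ has $i(g)\ge i$ and $j(g)\ge j$. Hence $w_z(e_i,f_j)\le h_i+h'_j$ for every split. By (1),

$$\mathsf{cut}_z(e_i,f_j)\ \ge\ (d_z(e_i)-2h_i)+(d_z(f_j)-2h'_j).\tag{3}$$

This shows that (2) is sufficient.

For necessity, let $\mu$ and $\nu$ be distributions on $\{1,\dots,p\}$ and $\{1,\dots,q\}$. Let $F$ be the expectation of the right side of (3) for $i\sim\mu$ and $j\sim\nu$. It is affine in $(\mu,\nu)$ and affine in the split.

Write $\mu[i]=\mu_1+\dots+\mu_i$, and define $\nu[j]$ likewise. For fixed $\mu,\nu$, the best split puts each $z_g$ on the side with the smaller prefix probability. The two rules permit this, because $\mu[p]=\nu[q]=1$. Therefore

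$$\max_{\text{split}}F=\mathbb E\,d_z(e_i)+\mathbb E\,d_z(f_j)-2\sum_{g\text{ spanning}}z_g\min\{\mu[i(g)],\nu[j(g)]\}.$$

Draw $\xi$ uniformly from $(0,1)$. Let $I$ and $J$ be the least indices with $\mu[I]\ge\xi$ and $\nu[J]\ge\xi$. Then $I\sim\mu$, $J\sim\nu$, and

$$\Pr[I\le i,\ J\le j]=\min\{\mu[i],\nu[j]\}.$$

So the maximum above equals $\mathbb E\,\mathsf{cut}_z(e_I,f_J)$, which is at least $k$.

By the minimax theorem, a single split achieves $F\ge k$ for all $\mu,\nu$. For that split, $\theta=\min_i(d_z(e_i)-2h_i)$ satisfies (2). ∎

The coupling in this proof is the classical optimal transport plan for Monge costs [Hof63].

### 3.2 Interesting edges and segments

A tree edge $e$ is *interested in* a tree edge $f$ if $w_x(e,f)\ge d_x(e)/3$.

**Observation 3.2.** *If the cut with tree edges $e,f$ is critical, then $e$ and $f$ are interested in each other.*

*Proof.* Both $d_x(e)$ and $d_x(f)$ are at least $\lambda$. By (1),

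$$2w_x(e,f)\ge d_x(e)-\lambda/\beta\ge(1-1/\beta)\,d_x(e).$$

The same holds with $e$ and $f$ exchanged. ∎

The *level* of a tree edge $e$ is $\lfloor\log_\beta|e^\downarrow|\rfloor$, so there are at most $L$ levels. Link $e$ to a child edge $e'$ if $e'$ is the only child edge with the same level as $e$. The links partition the tree edges into vertical paths, which we call *segments*. A path covers a segment *partially* if it contains some but not all of its edges.

**Claim 3.3.** *Every path of $T$ meets at most $2\beta L$ segments and covers at most $2L+2$ of them partially.*

*Proof.* Every path consists of at most two downward paths, so consider one of these. Levels do not increase along it. Within level $\ell$, it changes segment only at a vertex with at least two child edges of level $\ell$. Each change leaves behind at least $\beta^\ell$ of fewer than $\beta^{\ell+1}$ vertices. So the path meets at most $\beta$ segments per level.

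Every segment except the first is entered at its top. A segment is left before its bottom only if the path ends or the level drops, which happens at most once per level. Thus at most $L+1$ segments are covered partially. ∎

For each tree edge $e$, sample $\Theta(\log n)$ edges $g$ leaving $e^\downarrow$, with probabilities proportional to $x_g$. Let $\mathrm{Int}(e)$ be the set of segments met by their paths $\pi_g$. By Claim 3.3, $|\mathrm{Int}(e)|=O(\beta L\log n)$.

If $e$ is interested in $f$, each sampled path contains $f$ with probability at least $1/3$. So w.h.p., for all such pairs, $\mathrm{Int}(e)$ contains the segment of $f$.

### 3.3 Handling a general spanning tree

We create two kinds of blocks.

**Inner blocks.** Halve each segment recursively down to single edges. Call all the resulting intervals, including the segment itself, *pieces*. The two halves of a piece, listed outwards from its middle, form a block.

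**Outer blocks.** Let $A\ne B$ be segments. Mark $e\in A$ if $B\in\mathrm{Int}(e)$, and mark $f\in B$ if $A\in\mathrm{Int}(f)$. Cut $A$ at its vertex nearest to $B$, and cut $B$ at its vertex nearest to $A$. Each part of $A$ then lies on a common tree path with each part of $B$. For each of these at most four pairs of parts, the marked edges form a block, provided both lists are nonempty.

**Lemma 3.4.** *The blocks can be built in $m\beta^{O(1)}$ time and satisfy the following.*

1. *W.h.p., for every critical cut with exactly two tree edges, some block has one of them in each list.*
2. *Their total length is $n\beta^{O(1)}$.*
3. *Each $g\in E$ is undecided in $O(L^2)$ blocks.*
4. *Each $g\in E$ spans at most $\beta^{O(1)}$ blocks, not counting inner blocks contained in $\pi_g$. These blocks and the indices $i(g),j(g)$ can be listed in $\beta^{O(1)}$ time.*

*Proof.* (1) Two edges of one segment are separated by an inner block. Edges in different segments are both marked, by Observation 3.2 and the choice of $\mathrm{Int}$.

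(2) A tree edge $e$ lies in $O(\log n)$ inner blocks and at most $2|\mathrm{Int}(e)|$ outer blocks. The outer blocks are built by sorting the pairs $(e,B)$ with $B\in\mathrm{Int}(e)$, which gives the time bound.

(3) If $g$ is undecided in an outer block of $A,B$, then $\pi_g$ covers both segments partially. By Claim 3.3, there are $O(L^2)$ such blocks.

Suppose $g$ is undecided in an inner block of $A$. Then the interval $\pi_g\cap A$ contains both middle edges of the piece and neither end edge. So $A$ is covered partially, and the piece is the smallest one containing this interval. There are $O(L)$ such blocks.

(4) The path $\pi_g$ meets $O(\beta^2L^2)$ pairs of segments. In each partially covered segment, it meets $O(\log n)$ pieces without containing them. We enumerate these pairs and pieces and find the indices by binary search. ∎

## 4 Tree packing with few trees

The usual argument samples $\Theta(\log n)$ trees, which would leave each edge undecided too often. We use many trees only for cuts with a single tree edge, since those need no splits.

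From Theorem 2.1, independently sample $\Theta(L)$ *main trees* and $\Theta(\beta\log n)$ *extra trees*, with sufficiently large constants.

**Lemma 4.1.** *W.h.p., every critical cut contains exactly one edge of some extra tree or at most two edges of some main tree.*

*Proof.* Fix a critical cut, and let $X\ge1$ be the number of its edges in a sampled tree. Then

$$2-\Pr[X=1]+\Pr[X\ge3]\ \le\ \mathbb EX\ \le\ \frac{2(1+1/\beta)}{1-1/\beta}\ \le\ 2+\frac5\beta .$$

If $\Pr[X=1]\ge1/\beta$, then some extra tree has $X=1$ w.h.p.

Otherwise $\Pr[X\ge3]\le6/\beta\le\beta^{-1/2}$. The probability that $CL$ main trees all have $X\ge3$ is then at most $\beta^{-CL/2}\le n^{-C/2}$. A union bound over the critical cuts finishes the proof. ∎

**The local system.** Build the blocks of every main tree. A *type* of an edge $g$ is a choice of one of the two lists in each block where $g$ is undecided. By Lemma 3.4(3), an edge has $2^{O(L^3)}=\beta^{O(1)}$ types.

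Introduce a variable $z_{g,\sigma}\ge0$ for each type $\sigma$. From now on, $z_g$ abbreviates $\sum_\sigma z_{g,\sigma}$. In a block where $g$ is undecided, $z_g^P$ abbreviates the sum over the types that choose $P$, and $z_g^Q$ the sum over the others. For the remaining spanning edges, the two rules determine the split. Hence every nonnegative assignment gives a valid split in every block, without any equation.

The system has the following rows.

1. For each piece $R$ of each main or extra tree, with parent piece $R'$,
$$u_R=u_{R'}+\sum_{g:\ R\subseteq\pi_g,\ R'\not\subseteq\pi_g}z_g .$$
If $R$ is a whole segment, omit $u_{R'}$ and the condition on $R'$. These rows force $u_R=\sum_{g:R\subseteq\pi_g}z_g$. In particular, $u_{\{e\}}=d_z(e)$.
2. For each edge $e$ of each tree, $u_{\{e\}}\ge k$.
3. For each block, with $h_{p+1}=h'_{q+1}=0$,
$$h_i=h_{i+1}+\sum_{g:\,i(g)=i}z_g^P,\qquad h'_j=h'_{j+1}+\sum_{g:\,j(g)=j}z_g^Q .$$
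In the inner block of a piece $R$, the edges with $R\subseteq\pi_g$ contribute only to the row for $h_p$. We replace their sum by $u_R$.
4. For each block, the inequalities (2), with its own variable $\theta$ and with $u_{\{e\}}$ in place of $d_z(e)$.

Nonnegative slack variables turn the inequalities into equations.

**Lemma 4.2.** *The local system has $n\beta^{O(1)}$ rows and $m\beta^{O(1)}$ nonzeros, and can be built in $\tilde O(m\beta^{O(1)})$ time. Moreover:*

1. *Every $z\ge0$ with $z(S)\ge k$ for all $S$ extends to a solution.*
2. *W.h.p. the following holds for every assignment with nonnegative type and slack variables. If its residual has $\ell_1$-norm at most $\eta$, then $z(S)\ge k-7\eta$ for every critical cut $S$.*

*Proof.* Each tree has fewer than $2n$ pieces, so Lemma 3.4(2) bounds the number of rows. By Claim 3.3, an edge $g$ occurs in $O(\beta L+L\log n)$ rows of the first kind per tree. By Lemma 3.4(4), it occurs in $\beta^{O(1)}$ rows of the third kind. Each occurrence expands into $\beta^{O(1)}$ type variables. Every row has $O(1)$ other entries. This gives the size and time bounds.

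For (1), Lemma 3.1 provides a split and a value $\theta$ for each block. If $z_g>0$, choose $P$ with probability $z_g^P/z_g$, independently in each block where $g$ is undecided. Set $z_{g,\sigma}=z_g\Pr[\sigma]$. This realizes all the splits at once, and the remaining variables take their intended values.

For (2), summing rows shows that each variable $u$, $h$ or $h'$ is within $\eta$ of its intended value. By Lemma 4.1 and Lemma 3.4(1), there are two cases for a critical cut.

If it has exactly one edge in some sampled tree, a row of the second kind gives $z(S)\ge k-2\eta$.

Otherwise $z(S)=\mathsf{cut}_z(e_i,f_j)$ in some block. Add the two corresponding inequalities of (2) and apply (3). The two $u$-variables lose at most $2\eta$, the terms $2h_i$ and $2h'_j$ lose at most $4\eta$, and the two rows themselves lose at most $\eta$. ∎

## 5 High-accuracy algorithms

### 5.1 Main algorithm: Proof of Theorem 1.2

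Put $\lambda=k-\varepsilon/2$, $\gamma=1/(\beta+1)$ and $\tau=\lceil\gamma^{-1}\ln(2km/\varepsilon)\rceil$.

> **Algorithm 1: Solving a connectivity program**
>
> 1. Set $x^0_g=k$ for every edge $g$.
> 2. For $t=0,\dots,\tau-1$:
>    * Build the local system for $x^t$ and $\lambda$, with fresh randomness.
>    * Form the LP that minimizes $c^\top(z,y)$ subject to the local system, $M(z,y)=b$ and $y\ge0$.
>    * Compute an $(\varepsilon/14)$-solution, and let $(z^t,y^t)$ be its value of $(z,y)$.
>    * Set $x^{t+1}=(1-\gamma)x^t+\gamma z^t$.
> 3. Output the average $(\bar z,\bar y)$ of the points $(z^t,y^t)$, with weights proportional to $(1-\gamma)^{\tau-1-t}$.

**Size of the LPs.** Substituting the type variables into $M$ multiplies its number of nonzeros by $\beta^{O(1)}$ and adds no row. The explicit constraints imply $\sum_gz_g\le U$. Hence all $u,h,h'$ lie in $[0,U]$, and (2) gives $|\theta|\le U$. After shifting each $\theta$ by $U$, all variables are nonnegative and the LP is $\mathrm{poly}(nU)$-bounded. Lemma 4.2 now gives the claimed sizes and the bound on the remaining work.

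By Lemma 4.2(1), every LP is feasible and has optimum at most the optimum $\mathrm{OPT}$ of the connectivity program.

**Claim 5.1.** *W.h.p., $x^t(S)\ge\lambda$ for all $t$ and $S$.*

*Proof.* This holds for $t=0$ because $G$ is connected. Assume it holds for $t$.

If $S$ is critical for $x^t$, Lemma 4.2(2) gives $z^t(S)\ge k-\varepsilon/2=\lambda$. Hence $x^{t+1}(S)\ge\lambda$.

If $S$ is not critical, then $z^t\ge0$ gives $x^{t+1}(S)\ge(1-\gamma)(1+1/\beta)\lambda=\lambda$. ∎

**Correctness.** Every $(z^t,y^t)$ is nonnegative, has residual at most $\varepsilon$, and costs at most $\mathrm{OPT}+\varepsilon$. By convexity, the same holds for the output.

Let $\rho=(1-\gamma)^\tau\le\varepsilon/(2km)$. Then $x^\tau=\rho x^0+(1-\rho)\bar z$. For every $S$,

$$\bar z(S)\ \ge\ x^\tau(S)-\rho\,x^0(S)\ \ge\ \lambda-\rho km\ \ge\ k-\varepsilon .$$

This proves Theorem 1.2. ∎

### 5.2 The Held–Karp relaxation: Proof of Theorem 1.1

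**Part 2.** An optimal solution of (HK) has $x_g\le2$ for all $g$. So we may add the single row $\sum_gx_g+y=2m$, which makes (HK) a connectivity program.

Apply Theorem 1.2 with accuracy $\eta=\varepsilon/4$, and multiply the output by $2/(2-\eta)$. The result is feasible. Since the costs are positive integers, $\mathrm{OPT}\ge2$, and the result costs at most $(1+\varepsilon)\mathrm{OPT}$. The LPs have $n^{1+o(1)}$ rows and $mn^{o(1)}$ nonzeros. Theorem 2.2 gives both time bounds; the constant 2.38 there is rounded up, so it absorbs the $n^{o(1)}$ factors.

**Part 1.** Assume $n\ge4$. In the asymmetric case, treat each arc as an undirected edge. The degree equations make the weights entering and leaving any set equal, so the cut constraints become $x(S)\ge2$.

Both LPs are thus connectivity programs with $O(n)$ rows and $O(n^2)$ nonzeros. Theorems 1.2 and 2.2 give an $\eta$-solution $\bar z$ in $\tilde O(n^{2.5+o(1)})$ time. It remains to make it exactly feasible.

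First we correct the degrees. In the symmetric case, take a spanning tree with one more edge closing a triangle. Adjust edges from the leaves inwards, and then solve the three equations of the triangle. In the asymmetric case, use a spanning tree of the bipartite graph of tails and heads. The last equation holds automatically, because the total in- and out-residuals agree.

In both cases at most $2n$ entries change, each by at most $\eta$. The new vector $z'$ has exact degrees, entries at least $-\eta$, and cuts of weight at least $2-(2n+1)\eta$.

Let $a$ be the feasible point with all entries equal. Its entries exceed $1/n$, and for $2\le|S|\le n-2$,

$$a(S)=\frac{2|S|(n-|S|)}{n-1}\ge\frac83 .$$

Therefore $(1-4n\eta)z'+4n\eta\,a$ is nonnegative and satisfies these cuts. The other cuts are degree constraints. The two corrections change the cost by $O(n^2U\eta)$, so a small enough $\eta=\Theta(\varepsilon/(n^2U))$ suffices. ∎

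## 6 From linear programming to the Held–Karp relaxation

### 6.1 Three-variable systems

A *triple system* has real variables and constraints of the forms $\zeta_i+\zeta_j+\zeta_l=0$ and $\zeta_i+\zeta_j+\zeta_l\ge0$, with $i,j,l$ distinct.

Fix a $U$-bounded LP with $N$ nonzeros. Put $D=\lceil4/\varepsilon\rceil$, and let $\phi$ be a multiple of $1/D$ with $|\phi|\le U^2+1$.

**Lemma 6.1.** *In $\tilde O(N)$ time one can build a triple system whose variables include $v$, $t$ and $o$, with the following properties for some $B=\mathrm{poly}(NU/\varepsilon)$.*

1. *Every feasible $v$ with $c^\top v\le\phi$ extends to a solution with $t=1$, $o=0$ and all values in $[-B,B]$.*
2. *Suppose an assignment violates each constraint by at most $\xi$. Then $|o|=O(\xi)$, and each of the conditions $v\ge0$, $Mv=tb$ and $c^\top v\le t\phi$ holds up to $\ell_1$-error $B\xi$.*

*Proof.* Take four variables, two of which are called $o$ and $o'$, and require every three of them to sum to zero. This system is nonsingular, so it forces all four to be $O(\xi)$.

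The equation $\zeta+\zeta'+o=0$ negates a variable, and two negations copy it. The equation $\zeta_1+\zeta_2+\zeta_3=0$, followed by a negation, adds two variables. Comparing $\zeta+o+o'$ with zero imposes $\zeta=0$ or $\zeta\ge0$.

By repeated doubling, each term of $Mv-tb$ and of $D\phi t-Dc^\top v$ needs $O(\log(U/\varepsilon))$ additions. We compute these forms and impose the required conditions on them and on $v$. Doubling $s$ times multiplies values and errors by $O(2^s)$, and summing terms adds them. Both therefore grow by at most $\mathrm{poly}(NU/\varepsilon)$. ∎

By repeating constraints, we may assume that their number $s$ is odd and at least 7, and that every variable occurs in at least two of them.

### 6.2 The graph

Number the constraints $0,\dots,s-1$. Add eight *background variables*, and regard each as occurring in every constraint. Each constraint now has eleven variables.

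For each constraint, create a *ring*. This is a cycle on 22 vertices whose edges are alternately called *unit* and *heavy*. Assign its eleven heavy edges to its eleven variables.

For each variable, arrange the rings where it occurs in a cyclic order. Join its heavy edges into one cycle by *light* edges between consecutive rings. Four background variables use the order $0,1,2,\dots$, and the other four use $0,2,4,\dots$ modulo $s$. The remaining orders are arbitrary.

Every vertex has one edge of each kind, so the graph is cubic, with $m=33s$ edges. Let $x^\circ$ give weight $1$ to unit edges, $10/11$ to heavy edges and $1/11$ to light edges.

Call a set *basic* if it is a single vertex, the two ends of a unit edge, or a ring. Every basic set has $x^\circ(S)=2$.

**Claim 6.2.** *If neither $S$ nor its complement is basic, then $x^\circ(S)\ge2+1/11$.*

*Proof.* The number of ring edges in the cut is even. If it is at least four, the cut has weight at least $40/11$.

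Suppose it is zero. Then each side contains at least two rings. If the rings of $S$ are consecutive in the first background order, the cut crosses that order twice and the second order four times. Otherwise it crosses the first at least four times and the second at least twice. Either way it contains at least 24 light edges.

Suppose it is two, so that exactly one ring is divided, into two arcs. If there are other rings on both sides, each background variable contributes a light edge, and the weight is at least $28/11$.

Otherwise, after complementing, $S$ is an arc of $j$ vertices, and all $j$ of its light edges are cut. For $j\ge3$ the weight is at least $23/11$. The only smaller non-basic arc consists of the ends of a heavy edge, and it has weight $24/11$. ∎

Let $\mathcal B$ consist of all single vertices, all unit pairs, and the rings of the *equality* constraints. Fix one light edge $g_i$ for each variable $i$. For a large integer $K$, define positive integer costs by

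$$\hat c^\top x=K\sum_{S\in\mathcal B}x(S)-x_{g_t}+x_{g_o}.$$

### 6.3 Proof of Theorem 1.3

Suppose that $\phi$ is at least the optimum of the LP, and put $\eta=1/(11mB)$.

**A cheap solution exists.** Scale the solution from Lemma 6.1(1) by $\eta$ to obtain $\zeta$, and set the background variables to zero. Starting from $x^\circ$, add $\zeta_i$ to the light edges of each variable $i$ and subtract $\zeta_i$ from its heavy edges.

Single vertices and unit pairs keep cut weight 2. A ring has cut weight $2+2(\zeta_i+\zeta_j+\zeta_l)\ge2$, with equality for equality constraints. Each edge changes by at most $1/(11m)$. So the weights stay nonnegative, and by Claim 6.2 all other cuts stay at least 2. This feasible point of (HK) costs $2K|\mathcal B|-\eta$.

**Every cheap solution can be decoded.** For $\varepsilon'=\eta/(4K|\mathcal B|)$, a feasible $(1+\varepsilon')$-approximate solution $x$ costs at most $2K|\mathcal B|-\eta/2$. Let $\xi=\sum_{S\in\mathcal B}(x(S)-2)$, a sum of nonnegative terms. Then

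$$K\xi+\eta/2\ \le\ x_{g_t}-x_{g_o}\ \le\ 2+\xi ,$$

so $\xi\le2/(K-1)$.

A unit edge $uv$ has weight $(x(\{u\})+x(\{v\})-x(\{u,v\}))/2$, which is within $\xi$ of 1. Hence the heavy and light edges at any vertex sum to within $2\xi$ of 1. Walking around the cycle of variable $i$ shows that all its light edges are within $4m\xi$ of $x_{g_i}$.

Let $\Lambda$ be the sum of $x_{g_i}$ over the background variables. For the other variables, put

$$\zeta_i=x_{g_i}+(\Lambda-1)/3 .$$

The ring of a constraint on $i,j,l$ has cut weight $2+2(\zeta_i+\zeta_j+\zeta_l)\pm O(m\xi)$. This weight is at least 2, and for an equality constraint it is at most $2+\xi$. So $\zeta$ satisfies the triple system up to error $O(m\xi)$.

Also $\zeta_t-\zeta_o\ge\eta/2$ and $|\zeta_o|=O(m\xi)$, so $\zeta_t\ge\eta/4$ when $K$ is large. Divide $\zeta$ by $\zeta_t$, read off $v$, and replace its negative entries by zero. By Lemma 6.1(2), a sufficiently large $K=\mathrm{poly}(NU/\varepsilon)$ gives

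$$v\ge0,\qquad\|Mv-b\|_1\le\varepsilon,\qquad c^\top v\le\phi+\varepsilon/2.\tag{4}$$

**Finding the optimum.** For a given $\phi$, run this procedure and accept if it produces a vector satisfying (4). Every $\phi\ge\mathrm{OPT}$ is accepted, and $|\mathrm{OPT}|\le U^2$.

Binary search over the multiples of $1/D$ therefore finds an accepted $\phi$ with $\phi-1/D<\mathrm{OPT}$, using $O(\log(U/\varepsilon))$ calls. Its vector is an $\varepsilon$-solution. ∎

Corollary 1.4 follows from Theorem 1.3 and the reduction in Part 2 of Section 5.2.

## 7 Open problems

Corollary 1.4 ties the complexity in terms of $m$ to that of linear programming, but it does not show that $n^{2.5}$ is the right bound for dense instances. Can they be solved in matrix multiplication time? By Theorem 1.2, a sufficiently fast solver for sparse LPs with few rows would suffice.

Our overhead is $2^{O(\log^{3/4}n)}$. Can it be made polylogarithmic while keeping $\tilde O(n)$ rows? Finally, the number of LPs we solve grows with $\log(1/\varepsilon)$. It is open whether $n^{o(1)}$ calls to an exact LP solver, on instances of almost-linear size, yield an exact Held–Karp optimum.
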